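# A Polylogarithmic Price of Anarchy for Nash Flows over Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Nash flows over time describe selfish traffic in a network of first-in-first-out queues, where each user must cross the congestion left by earlier users. A central open problem for this model is to bound the price of anarchy, which compares the time an equilibrium needs to route a given amount of traffic with the time a planner needs. The known constant bounds require a special topology, or an authority that lowers capacities or the inflow.

We show that the worst-case price of anarchy is polylogarithmic in the size of the network. In every single-source, single-sink network with $m$ edges, an equilibrium finishes within a factor $1+1/m$ of the time a planner needs for $O(\log^2 m)$ times as much traffic. Hence the price of anarchy is $O(\log^2 m)$, whatever the capacities, transit times and inflow rate. The proof uses threshold potentials resembling those that Gaitonde and Tardos introduced for strategic queuing systems. As a partial converse, the traffic factor must be $\Omega(\log m/\log\log m)$, and the price of anarchy can be as large as $(\log m)^{1/4-o(1)}$.

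## 1 Introduction

This paper asks how much time is lost when the users of a queuing network choose their own routes. We bound the loss in every network with one source and one sink, in terms of the number of edges alone.

Static selfish routing is well understood. For example, an equilibrium costs no more than an optimal routing of twice the traffic [14]. Static models, however, have no memory, while real queues persist. The standard model with this feature is Vickrey's fluid queuing model [16], whose equilibria were characterized by Koch and Skutella [12]. They are called Nash flows over time, or dynamic equilibria.

Their efficiency has proved hard to analyze. Bhaskar, Fleischer and Anshelevich [1] showed that the makespan of an equilibrium is within a factor $e/(e-1)$ of optimal if edge capacities are first reduced suitably. Correa, Cristi and Oosterwijk [6] showed that it suffices to reduce the inflow rate. They conjectured that a higher inflow never increases the makespan, which would extend their bound to all instances. Correa has recently reported a counterexample to that conjecture ([5], as cited in [11]). For unmodified general networks, we know of no bound in terms of $m$ that improves on the easy $O(m)$.

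**Our Results.** Let $\mathrm{EQ}(M)$ and $\mathrm{OPT}(M)$ be the equilibrium and optimal times needed to route mass $M$. Our main result, Theorem 3.1, is
$$\mathrm{EQ}(M)\le \Big(1+\frac1m\Big)\,\mathrm{OPT}\big(50\ln^2(m+2)\cdot M\big).$$
This is a dynamic counterpart of the bicriteria bound of [14]. It gives a price of anarchy of at most $100\ln^2(m+2)$, for both the makespan and the average arrival time. Theorem 3.3 shows that the factor on the traffic cannot be $o(\log m/\log\log m)$, and that the price of anarchy can be $\Omega((\log m/\log\log m)^{1/4})$. The order of growth is therefore $(\log m)^{\Theta(1)}$. We do not determine the exponent.

**Our Techniques.** We argue threshold by threshold, following Gaitonde and Tardos [9], who study learning queues when older packets have priority. They describe the state by ages instead of queue sizes. For each threshold they sum, over the queues, the arrival rate times the excess of the age over the threshold. They analyze each of these potentials using only the queues above the threshold, and then sum over all thresholds.

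In a Nash flow over time, earlier particles also have priority everywhere. We use the analogous potentials, which sum, over the edges, the capacity times the excess of the queuing delay over a threshold. On each edge we apply the logarithmic drift inequality from [6].

Two new steps are needed. First, the part of the network above a threshold is defined by the delay a node has *yet to accumulate*. Second, flow can cross a threshold many times, so the thresholds cannot be treated separately. We show that each upward crossing is paid for by a queue that survives to the end. With the right weights on the thresholds, the crossing terms are absorbed by the potential itself.

**Further Related Work.** Existence of equilibria is proved in [3], uniqueness in [13], and long-run behavior is studied in [4]. On chains of parallel links the price of anarchy is exactly $e/(e-1)$ [6, 15], and [2] studies topologies on which monotonicity holds. If one instead compares the amounts delivered by the same deadline, the ratio is unbounded [12]. Bounds for users who react only to current delays appear in [10].

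## 2 Preliminaries

**Notation.** We write $e=vw$ for an edge from $v$ to $w$, $[a]_+=\max\{a,0\}$, and $|f|$ for the value of a static flow $f$. Primes denote derivatives with respect to the particle index $\varphi$.

**Fluid Queuing Model.** An instance is a directed graph with $m$ edges, a source $s$, a sink $t$, an inflow rate $u>0$ and a mass $M>0$. Each edge has a capacity $\nu_e>0$ and a transit time $\tau_e\ge0$. Every node is reachable from $s$, and every cycle has positive transit time. The dynamics are as follows.

1. Particle $\varphi\in[0,M]$ appears at $s$ at time $\ell_s(\varphi)=\varphi/u$.
2. A particle entering $e$ joins a first-in-first-out queue served at rate $\nu_e$, and then travels for time $\tau_e$.
3. In an equilibrium, particles use only paths that reach each node as early as possible.

Let $x_e(\varphi)$ be the mass of particles in $[0,\varphi]$ that use $e$. Let the *label* $\ell_v(\varphi)$ be the earliest time at which particle $\varphi$ can reach $v$. Since no particle is overtaken, $\varphi$ would leave $e=vw$ at the *timestamp*
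$$\theta_e(\varphi)=\max_{0\le\psi\le\varphi}\Big\{\ell_v(\psi)+\tau_e+\frac{x_e(\varphi)-x_e(\psi)}{\nu_e}\Big\},\qquad\text{and}\qquad \ell_w=\min_{e=vw}\theta_e\quad(w\ne s).\tag{1}$$
The edge is *active* if $\theta_e=\ell_w$. The makespan is $\mathrm{EQ}(M)=\ell_t(M)$. We use the following standard facts.

**Fact 2.1** ([12]; [3, Sections 2–4]). *Equilibria exist. In each of them the functions $\ell_v$ and $x_e$ are nondecreasing, absolutely continuous, and satisfy (1). An edge is active exactly when $\ell_w\ge\ell_v+\tau_e$. Its queuing delay is $q_e=[\ell_w-\ell_v-\tau_e]_+$, and $q_e(0)=0$. For almost every $\varphi$:*

*(a) $x'$ is an $s$–$t$ flow of value $1$ on the active edges. These form an acyclic graph, so $x'_e\le1$.*

*(b) $x'_e\le\nu_e\ell'_w$, with equality if $q_e>0$.*

Our baseline is the time $\mathrm{OPT}(M)$ that a central planner needs.

**Theorem 2.2** ([8, 7]). *We have*
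$$\mathrm{OPT}(M)=\min_f\frac{M+\sum_e\tau_ef_e}{|f|},$$
*where $f$ ranges over static $s$–$t$ flows with $f\le\nu$ and $0<|f|\le u$. In particular, $\mathrm{OPT}(\kappa M)\le\kappa\,\mathrm{OPT}(M)$ for $\kappa\ge1$.*

For the upper bound, we add a node $s_0$ with $\ell_{s_0}\equiv0$ and an edge $s_0s$ of capacity $u$ and transit time $0$. Properties (a) and (b) then hold with source $s_0$. We put
$$n=m+2,\qquad T=\ell_t(M),\qquad \gamma_e=q_e(M).$$
Thus $n\ge3$, there are fewer than $n$ edges, and $\gamma_e$ is the delay that the last particle would meet on $e$.

**The Need for Thresholds.** The next two lemmas contain the approach of [1, 6].

**Lemma 2.3.** *Every static $s_0$–$t$ flow $f$ satisfies $|f|T\le\sum_ef_e(\tau_e+\gamma_e)$. Moreover, $\gamma_e\le T$ for every edge.*

**Proof.** We have $|f|T=\sum_{e=vw}f_e(\ell_w(M)-\ell_v(M))$, and each difference is at most $\tau_e+\gamma_e$.

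If $\gamma_e>0$, consider the last interval on which $q_e>0$. The label $\ell_w$ increases on this interval, and by (b) it does so only while flow uses $e$. That flow continues to $t$ along active edges, so $\ell_w\le\ell_t\le T$ at those times. Hence $\gamma_e\le\ell_w(M)\le T$. ∎

**Lemma 2.4.** *For almost every $\varphi$, each edge $e=vw$ satisfies $\nu_eq'_e\le x'_e$. If $x'_e>0$ and $v\ne s_0$, then $\ell'_v,\ell'_w>0$ and*
$$\nu_eq'_e\le x'_e\ln(\ell'_w/\ell'_v).$$

**Proof.** By (b), a node that receives flow has a label with positive derivative. If $q_e>0$, then $\nu_eq'_e=x'_e-\nu_e\ell'_v\le x'_e$. When also $x'_e>0$, this equals $x'_e(1-\ell'_v/\ell'_w)$, and we use $1-a\le\ln(1/a)$.

Almost everywhere on $\{q_e=0\}$ we have $q'_e=0$. If flow uses $e$ there, then $\ell_w=\ell_v+\tau_e$, and $\ell'_w=\ell'_v$ almost everywhere on that set. ∎

The first inequality gives $\nu_e\gamma_e\le M$, and so a price of anarchy of at most $m+1$. The second telescopes along paths, and bounds $\sum_e\nu_e\gamma_e$ by about $M\ln(uT/M)$. This is useful only when $u$ is small. Indeed, on a path whose capacities halve at every edge, the sum is of order $mM$.

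Most queues in that example are too short to matter. They cannot simply be ignored, because a draining queue concentrates flow [4], and concentrated flow can build long queues elsewhere. We must show that short queues cannot be turned into long ones efficiently.

## 3 Equilibria in Queuing Networks

**Dual Description: Remaining Delay.** For a node $v$, let
$$D_v(\varphi)=\ell_v(M)-\ell_v(\varphi).$$
Given a threshold $d>0$, call $v$ *settled* at $\varphi$ if $D_v(\varphi)\le d$, and *unsettled* otherwise. A settled node stays settled, and $s_0$ is always settled. If $e=vw$ is active at $\varphi$, then
$$D_w(\varphi)-D_v(\varphi)\le\ell_w(M)-\ell_v(M)-\tau_e\le\gamma_e.\tag{2}$$
So flow can move to a node with more remaining delay only across an edge that ends up with a queue.

### Efficiency of Nash Flows over Time

**Theorem 3.1.** *Let $\kappa=50\ln^2(m+2)$. Every equilibrium of every instance with $m$ edges satisfies*
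$$\mathrm{EQ}(M)\le\Big(1+\frac1m\Big)\mathrm{OPT}(\kappa M)\le2\kappa\,\mathrm{OPT}(M).$$

Set $\alpha=1/(20\ln^2n)$. We use the potentials
$$\Phi_d=\sum_e\nu_e[\gamma_e-d]_+,\qquad \Phi=\sum_e\nu_e\gamma_e\Big(\frac{\gamma_e}{T}\Big)^{\alpha}.$$
Since $\gamma_e\le T$, they are related by
$$\int_0^T\Phi_d\,\Big(\frac dT\Big)^\alpha\frac{\mathrm dd}{d}=\frac{\Phi}{\alpha(1+\alpha)}.\tag{3}$$

**Proof.**

**Summary of the Main Ideas.** For a fixed $d$, we apply Lemma 2.4 to the edges that have an unsettled endpoint. The logarithms telescope, except where flow crosses the threshold. Crossings into settled nodes are cheap, as those nodes have little delay left to gain. Crossings into unsettled nodes are charged, through (2), to the final queue on the edge used. Each edge is charged $O(\ln n)$ times its term in $\Phi$, over a range of $\ln d$ of length $O(\ln n)$. The left side of (3) gives it credit over a range of length $1/\alpha$, which is larger.

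**A single threshold.** Fix $d\in(0,T]$ and put $y=nd/M$. For $e=vw$ define
$$I_e(d)=\{\varphi:\ x'_e>0,\ D_v\le d<D_w\},\qquad J_e(d)=\int_{I_e(d)}x'_e\Big(1+\ln\frac{y}{\ell'_w}\Big)\mathrm d\varphi .$$

**Claim 3.1.** $\ \Phi_d\le M\big(2+\ln(T/d)\big)+\sum_eJ_e(d)$.

*Proof.* Let $H_v=\ln(\ell'_v/y)$ if $v$ is unsettled and $\ell'_v>0$, and let $H_v=0$ otherwise. By flow conservation,
$$\sum_{e=vw}x'_e(H_w-H_v)=H_t.\tag{4}$$
Edges with two settled endpoints contribute zero to (4). Edges with $x'_e=0$ contribute zero and have $q'_e\le0$. For the other edges, Lemma 2.4 gives three cases.

- If both endpoints are unsettled, then $\nu_eq'_e\le x'_e(H_w-H_v)$.
- If only $v$ is unsettled, then $\nu_eq'_e\le x'_e(H_w-H_v)+x'_e\ln(\ell'_w/y)$. The last term is at most $\ell'_w/y$, since $x'_e\le1$.
- If only $w$ is unsettled, then $\nu_eq'_e\le x'_e=x'_e(H_w-H_v)+x'_e(1+\ln(y/\ell'_w))$.

Sum over the edges with an unsettled endpoint, apply (4), and integrate over $\varphi$.

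On the left, edge $e$ contributes $\nu_eq_e(\varphi_e)$, where $\varphi_e$ is the first time both its endpoints are settled. After that time $\ell_w$ rises by at most $d$, so $q_e(\varphi_e)\ge[\gamma_e-d]_+$. The left side is thus at least $\Phi_d$.

On the right, Jensen's inequality gives
$$\int_0^MH_t\le\int_0^M\ln\Big(1+\frac{\ell'_t}{y}\Big)\le M\ln\Big(1+\frac T{nd}\Big)\le M\Big(1+\ln\frac Td\Big).$$
A settled label rises by at most $d$ in total, so the extra terms in the second case add up to at most $nd/y=M$. The extra terms in the third case are the $J_e(d)$. ∎

**Charging the crossings.**

**Claim 3.2.** *For every edge $e$,*
$$\int_0^TJ_e(d)\Big(\frac dT\Big)^\alpha\frac{\mathrm dd}d\le8\ln^2n\cdot\nu_e\gamma_e\Big(\frac{\gamma_e}T\Big)^\alpha+\frac{4M\ln n}{n}.$$

*Proof.* If $\gamma_e=0$, then $I_e(d)$ is a null set by (2). Assume $\gamma_e>0$, and write
$$E=\nu_e\gamma_e,\qquad r=d/\gamma_e,\qquad X(d)=\int_{I_e(d)}x'_e\,\mathrm d\varphi .$$
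By (2), $d<D_w\le d+\gamma_e$ on $I_e(d)$. So $\ell_w$ rises by at most $\gamma_e$ over this set, and Fact 2.1(b) gives
$$X(d)\le E.\tag{5}$$
Let $\xi\in(0,1]$. Using $\ell'_w\ge x'_e/\nu_e$ and $1+\ln a\le a$, we get
$$x'_e\Big(1+\ln\frac y{\ell'_w}\Big)\le x'_e\ln\frac1\xi+x'_e\Big(1+\ln\frac{\xi y\nu_e}{x'_e}\Big)\le x'_e\ln\frac1\xi+\xi y\nu_e.$$
Now integrate over $I_e(d)$, note that $y\nu_eM=nrE$, and take $\xi=\min\{1,(nr)^{-2}\}$. This yields
$$J_e(d)\le E\min\Big\{nr,\frac1{nr}\Big\}+2X(d)\,[\ln(nr)]_+.\tag{6}$$

We integrate (6) against the weight $(d/T)^\alpha\,\mathrm dd/d=(\gamma_e/T)^\alpha r^\alpha\,\mathrm dr/r$. The first term gives at most $3E(\gamma_e/T)^\alpha$, because
$$\int_0^\infty\min\Big\{nr,\frac1{nr}\Big\}r^\alpha\frac{\mathrm dr}r=n^{-\alpha}\Big(\frac1{1+\alpha}+\frac1{1-\alpha}\Big)\le3.$$
For $1/n\le r\le n$, we use (5) and $n^\alpha\le1.06$. On this range the second term gives at most
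$$2E\Big(\frac{\gamma_e}T\Big)^\alpha n^\alpha\int_{1/n}^n\ln(nr)\frac{\mathrm dr}r\le5\ln^2n\cdot E\Big(\frac{\gamma_e}T\Big)^\alpha.$$

For $r>n$, bound $(d/T)^\alpha$ by $1$ and exchange the integrals over $d$ and $\varphi$. By (2), the thresholds $d$ with $\varphi\in I_e(d)$ form an interval of length at most $\gamma_e$. On this range $\ln(nr)/d\le2\ln n/(n\gamma_e)$. Since $x_e(M)\le M$, the contribution is at most $4M\ln n/n$. Adding the three bounds proves the claim. ∎

**Summing over thresholds.** Integrate Claim 3.1 against the same weight over $(0,T]$. By (3) and Claim 3.2,
$$\frac\Phi{\alpha(1+\alpha)}\le M\Big(\frac2\alpha+\frac1{\alpha^2}\Big)+8\ln^2n\cdot\Phi+4M\ln n.$$
Multiply by $\alpha$. As $1/(1+\alpha)\ge0.95$ and $8\alpha\ln^2n=0.4$, we obtain $0.55\,\Phi\le M(20\ln^2n+2.2)$. Hence $\Phi\le41M\ln^2n$.

**Comparing with the planner.** Call $e$ *long* if $\gamma_e\ge T/n^2$. A long edge has $(\gamma_e/T)^\alpha\ge n^{-2\alpha}>0.9$, so
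$$\sum_{e\text{ long}}\nu_e\gamma_e\le\Phi/0.9\le\kappa M.$$
Let $f$ attain the minimum in Theorem 2.2 for mass $\kappa M$, and extend it to the edge $s_0s$. We may take $f$ acyclic, so that $f_e\le\min\{\nu_e,|f|\}$. Lemma 2.3 gives
$$|f|T\le\sum_ef_e\tau_e+\kappa M+n\,|f|\,\frac T{n^2}=|f|\,\mathrm{OPT}(\kappa M)+\frac{|f|T}n.$$
Therefore $T\le(1+1/(m+1))\,\mathrm{OPT}(\kappa M)$. The second inequality of the theorem follows from Theorem 2.2. ∎

**Remark 3.1.** It matters that the thresholds look forward. Because the unsettled set only shrinks, each edge is counted on an initial interval, which begins with an empty queue. If edges could join later, they would bring in queues that the potential had never paid for.

**Corollary 3.2.** *The average arrival time in an equilibrium is at most $100\ln^2(m+2)$ times the least possible.*

**Proof.** Theorem 3.1 applies to each initial segment of the particles, so $\ell_t(\varphi)\le2\kappa\,\mathrm{OPT}(\varphi)$. No schedule delivers mass $\varphi$ before time $\mathrm{OPT}(\varphi)$. Integrate over $\varphi$. ∎

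We next give a partial converse, which shows that a polylogarithmic factor is needed.

**Theorem 3.3.** *There is a constant $c_0>0$ with the following property. Let $m$ be sufficiently large, let $R\ge2$ be an integer, and let $\lambda\ge1$ satisfy $\lambda R^4\le c_0\ln m/\ln\ln m$. Then there is an acyclic instance with at most $m$ edges in which every equilibrium satisfies*
$$\mathrm{EQ}(M)\ge\frac R4\,\mathrm{OPT}(\lambda M).$$

Taking $R=8$ bounds the traffic factor in Theorem 3.1 from below. Taking $\lambda=1$ gives the lower bound on the price of anarchy.

The proof is in the Appendix, and the idea is as follows. A *ladder* offers the planner many short paths. In equilibrium, each unit of flow crosses $K\approx\log m$ ladder edges of decreasing capacity, and so blocks $K$ of these paths at once. This spreads the unit out in time. It is concentrated again by $K$ draining queues that earlier flow has stored. Storing them takes only $O(\log K)$ units of flow on average, since the same particles fill many of them.

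## 4 Discussion and Open Problems

The worst-case price of anarchy for flows over time is polylogarithmic, and the main remaining question is its exponent. Our upper bound loses one logarithm in the charge for a crossing, and one in the range of thresholds at which an edge is charged. We do not know whether both losses are necessary.

Our proof uses the constant inflow rate to treat the source as a queue behind a settled node. Does the bound extend to arbitrary release times? With several sources, earlier particles no longer have priority everywhere, and a different argument seems necessary. It would also be interesting to replace exact best responses by no-regret learning, as in [9].

## 5 Appendix

This appendix proves Theorem 3.3. Its notation is independent of Section 3.

### 5.1 Basic Rules

We first work in *ideal* networks. These are acyclic and have $\ell_s\equiv0$. Transit times, now called lengths, may be negative, and capacities may be infinite. An edge of infinite capacity is a *wire*, and has length $0$ unless stated otherwise.

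A *routing* is a family of nondecreasing Lipschitz functions $x_e$ with $x_e(0)=0$, with labels given by (1), such that:

- $x_e$ is constant on every interval on which $e$ is inactive;
- each node other than $s$ *absorbs* a nondecreasing amount, namely its inflow minus its outflow.

In an equilibrium only $t$ absorbs. A routing restricts to any subnetwork that contains all edges entering its nodes. As $\ell_s$ is constant, we may reparametrize time freely.

**Lemma 5.1.** *Let $e=vw$, and let $\Delta$ denote the change since a time $\varphi_0$.*

*(R1) The quantity $\theta_e-x_e/\nu_e$ is nondecreasing. It is constant while $\ell_v+\tau_e\le\theta_e(\varphi_0)+\Delta x_e/\nu_e$, and also while $\ell_v+\tau_e<\theta_e$. Wires and unused edges have $\theta_e=\ell_v+\tau_e$.*

*(R2) If $\theta_e=a+\Delta x_e/c$ for constants $a$ and $c>0$, then $\Delta x_e=c[\ell_w-a]_+$.*

*(R3) If $\nu_e<\infty$, then $\Delta x_e\le\nu_e\Delta\ell_w$.*

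*(R4) If every edge $e$ carries at most $\nu_e/c$ per unit of absorbed flow, then every label rises by at most $1/c$ per unit.*

**Proof.** By (1), $\theta_e-x_e/\nu_e$ is the running maximum of $\ell_v+\tau_e-x_e/\nu_e$. This gives (R1). The upper bounds on $\Delta x_e$ in (R2) and (R3) hold at the last time $e$ was active, and $x_e$ has been constant since. The lower bound in (R2) is $\ell_w\le\theta_e$. Finally, (R4) follows from (1) by induction in topological order. ∎

We often argue by *continuation*. An inactive edge stays inactive for a while. So it suffices to compute the flow assuming that certain edges are inactive, and then check that they remain inactive until the stage ends.

### 5.2 Serving Nodes in a Prescribed Order

A *pull* $(y,\mu)$ is a stage in which only the node $y$ absorbs flow, in total $\mu$. A sequence of pulls $(y_1,\mu_1),\dots,(y_k,\mu_k)$ is a *program of rate $c$* if every routing that performs an initial part of it has two properties:

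- its flows are determined by the mass absorbed so far;
- during pull $i$, the labels of $y_i,\dots,y_k$ rise by at most $1/c$ per unit absorbed.

In the spirit of the deferred decisions of [9], the next lemma chooses lengths only after the earlier flow is known.

**Lemma 5.2.** *Given a program of rate $c$, one can add $O(k)$ edges and a node $z$ so that the following holds in every routing where only $z$ absorbs. After $z$ has absorbed $W$, its label is $W/c$. The first $2\sum_i\mu_i$ units perform the program in the original network, and later units use no original edge.*

**Proof.** Let $W_i=2(\mu_1+\dots+\mu_i)$. Add a path $s,z_1,\dots,z_k,z$ whose edges have length $0$ and capacity $c$. For each $i$, add two more edges:

- a *cap*, which is a wire $sz_i$ of length $(W_{i-1}+\mu_i)/c$;
- an *entry edge* $y_iz_i$ of capacity $c$, whose length makes its timestamp $W_{i-1}/c$ at the start of pull $i$.

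Assume inductively that the following hold when $W=W_{i-1}$. The first $i-1$ pulls are complete, and $z_1,\dots,z_{i-1}$ have reached the lengths of their caps. The remaining path edges have timestamp $W_{i-1}/c$. The remaining caps and entry edges are unused.

The labels of $z_1,\dots,z_{i-1}$ are now constant, so by (R3) these nodes receive further flow only through caps. Suppose the caps of $z_i,\dots,z_k$ and the entry edges after the $i$th are inactive. Then all flow enters $z_i$ by its path edge or its entry edge. By (R1), each of the two has timestamp $W_{i-1}/c+\Delta x_e/c$, so by (R2) they carry equal amounts. Thus $y_i$ absorbs $(W-W_{i-1})/2$, and
$$\ell_{z_i}=\frac{W_{i-1}}c+\frac{W-W_{i-1}}{2c}.$$
By (R1), the later path nodes have label $W/c$.

For $W<W_i$, the caps in question are indeed inactive. So is entry edge $j>i$, because the program has rate $c$, and so its timestamp is at least
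$$\frac{W_{j-1}}c-\frac{W_{j-1}-W}{2c}>\frac Wc.$$
At $W=W_i$ the hypothesis holds for $i+1$. After $W_k$, all flow uses the last cap and the edge $z_kz$. ∎

### 5.3 Concentrating Flow

Fix an integer $K\ge1$ and let $N=2^K$.

**Lemma 5.3.** *There is $Q\le50(1+\ln K)$ such that, for every real $\beta_0$, some ideal network with $O(NK)$ edges has the following properties. It has $N$ input nodes, each entered only by an edge from $s$ of capacity $1$ and length $\beta_0$. It also has an output $z$. In every routing where only $z$ absorbs, $\ell_z=W/N$ after mass $W$. The inputs receive one unit each, one after another in order, while $W\le NQ$, and they receive nothing else.*

We call this network a *concentrator*.

**Proof.** Call the inputs $b_{i,0}$ for $1\le i\le N$. For $1\le j\le K$, add a *storage edge* $a_{i,j}b_{i,j}$ of length $0$ and capacity $2^j$, and a *side wire* $b_{i,j-1}a_{i,j}$. Put $\beta_j=\beta_{j-1}+2^{1-j}$. We build a program of rate $N$ that first fills the storage edges and then drains them.

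**The tree for stage $j$.** Write $h=2^{1-j}$ and $\beta=\beta_{j-1}-h$. Let $B=B_j$ be the largest power of two with $B2^{B-1}\le2^j$. Maximality gives $8^B>2^j$, so $B>j/3$.

Take a root arc of depth $0$ and length $\beta$ leaving $s$. Each arc of depth less than $B$ has two child arcs leaving its head. The first has length $0$ and the second has length $-h$. Arcs of depth $k$ have capacity $C_k=2^{j+1-k}N/B$.

Replace each first child $vw$ of depth $k$ by $C_k/2^j$ storage edges of stage $j$ in parallel, attached by wires $va_{i,j}$ and $b_{i,j}w$. This number is an integer. Each depth uses $N/B$ storage edges, so we use every one exactly once.

**Filling.** For $j=1,\dots,K$ in turn, pull $2hC_B$ at each leaf of tree $j$, visiting first children before second children. This round has total mass $8N/B$. By induction on $j$, the nodes $b_{i,j-1}$ have label $\beta_{j-1}$ throughout it.

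Consider an arc of depth $k$ while the leaves below it are being pulled. Let $X\le2hC_k$ be the mass absorbed below it so far. We claim that its head has label $\beta+X/C_k$.

Assume the side wires into the current root-to-leaf path are inactive, and use induction on $k$. The root satisfies the claim by (R1). For either child of an arc that satisfies it, the tail label plus the length equals $\beta+X/(2C_k)$. For a second child, (R1) gives the claim.

For a first child with head $w$, each of its storage edges carries flow only when its timestamp equals $\ell_w$. So each carries at most $2^j(\ell_w-\beta)$, and summing gives $\ell_w\ge\beta+X/C_k$. For $X>0$ this exceeds the tail label. By (R1), a storage edge that has carried $x$ then has timestamp $\beta+x/2^j$, and this is at least $\ell_w$. The flow therefore splits equally, and the claim follows.

Until the arc is finished, $\beta+X/(2C_k)<\beta_{j-1}$. So the side wires are indeed inactive.

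After the round, every node of tree $j$ other than $s$ has label at least $\beta+2h=\beta_j$. Each storage edge of stage $j$ has timestamp $\beta_j$. It keeps this timestamp until it is drained, since its tail has label at most $\beta_{j-1}$. All arcs have capacity at least $C_B\ge N$, so (R4) gives the rate condition for these pulls.

**Draining.** Now pull one unit at $b_{i,K}$, for $i=1,\dots,N$. After $X<1$ of this unit, continuation and (R1) give $\ell_{b_{i,j}}=\beta_j+2^{-j}X$ for $0\le j\le K$. Indeed, the side wire reaches $a_{i,j}$ at time $\beta_{j-1}+2^{1-j}X<\beta_j$. So the wire from the tree is inactive, and all flow comes from input $i$. The label of $b_{i,K}$ rises at rate $1/N$, and those of the later $b_{i',K}$ are constant.

Apply Lemma 5.2 with $c=N$. The total mass is $NQ$, where $Q=2+16\sum_j1/B_j\le50(1+\ln K)$. ∎

### 5.4 The Ladder

Set
$$\eta=1/R,\quad\rho=1-\eta,\quad p_0=4R^2,\quad P=5R^3,\quad T=PQ,\quad\delta=\rho Q/N.$$
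For each integer $g$ with $p_0N\le g<PN$, create a *chain* $w^g_0,\dots,w^g_K$, fed by a wire $sw^g_0$ of length $g\delta$. Its $j$th edge $w^g_{j-1}w^g_j$ has length $0$ and capacity $1/(2^j\delta)$.

For $1\le j\le K$, add a *link* wire into $w^g_{j-1}$. It comes from $w_j^{g-2^{j-1}}$ if that chain exists. Otherwise it comes from $s$ and has length $(g+2^{j-1})\delta$. If $g+2^{j-1}\ge PN$, add an *exit* wire $w^g_jt$ of length $\eta T+2Q$.

**Lemma 5.4.** *Suppose the ladder is used only by pulls $(w^g_K,1)$, in increasing order of $g$. Let $g^*$ be the first unfinished index, or $PN$ if there is none. Then $\ell_{w^g_K}\le(g+N)\delta$ for all $g$. Moreover, the nodes of the chains $g\ge g^*$ and the tails of all exits have label at least $g^*\delta$.*

**Proof.** When pull $g$ begins, the link into $w^g_{j-1}$ has timestamp at least $(g+2^{j-1})\delta$, by induction on $g$. After $X<1$ units, flow along chain $g$ gives $w^g_j$ the label $(g+2^jX)\delta$ for $j\ge1$, while $w^g_0$ has label $g\delta$. So these links are inactive, and only chain $g$ is used. The label of $w^g_j$ ends at $(g+2^j)\delta$ and stays there. This proves the upper bound.

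Every edge entering the chains $g\ge g^*$ from outside has timestamp at least $g^*\delta$, and the lengths inside are zero. Finally, an exit from a finished chain has tail label $(g+2^j)\delta\ge PN\delta$. ∎

### 5.5 Proof of Theorem 3.3

**The network.** Chain $g$ belongs to *period* $p=\lfloor g/N\rfloor$. Put $L_p=(p+2)\rho Q$ and $\sigma_p=L_p+Q$. Since $\eta^2p\ge4$, we have $\eta^2(p+2)\ge3+\eta$, which rearranges to
$$pQ-Q-\eta\sigma_p\ge L_p.\tag{7}$$
In particular, $\sigma_p<pQ$.

For each chain $g$ of period $p$, add new nodes $v,a,b,y$ and the following edges.

| Edge | Capacity | Length |
|---|---|---|
| $sv$ | $1/\rho$ | $-Q$ |
| $va$, $\ w^g_Ka$, $\ by$ | $\infty$ | $0$ |
| $ab$ | $1$ | $0$ |
| $sy$ | $\infty$ | $L_p$ |
| $yt$ | $1$ | $Q$ |
| $vt$ | $1/\rho$ | $\eta\sigma_p+Q$ |

For each period, add a concentrator with $\beta_0=L_p$. Its inputs are the $N$ nodes $b$ of that period, in order, with the edges $ab$ replacing the input edges. Join its output to $t$ by a wire of length $pQ$. The network is acyclic and has $O(R^3K2^K)$ edges.

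**The equilibrium.** Take any equilibrium and write $\sigma=\ell_t$. Initially $\sigma=0$, with the minimum attained by the edges $yt$. We show that, while $\sigma\le T$, the following open conditions hold for every chain $g$ and its period $p$.

- (G1) $\ell_{w^g_K}<L_p$.
- (G2) $\ell_{w^g_K}>\rho\sigma-Q$ whenever $\sigma\le\sigma_p$.
- (G3) All exits are inactive.

They hold initially by Lemma 5.4. Assume they hold up to some time, and consider period $p$.

*Stage $\sigma\le\sigma_p$.* By continuation, the only flow through $v,a,b,y$ follows the path $s,v,a,b,y,t$. After mass $X$, we have $\ell_v=\rho X-Q$ and $\ell_b=\ell_y=X-Q$. The edge $yt$ has timestamp $X$, so $X=\sigma$ by (R2).

The other edges are indeed inactive for $\sigma<\sigma_p$. For $w^g_Ka$ this is (G2), and for $sy$ it is $X-Q<L_p$. The edge $vt$ has timestamp $\rho\sigma+\eta\sigma_p>\sigma$. The concentrator is unused and its inputs are $\sigma_p-\sigma$ below $L_p$. So its output wire has timestamp at least $pQ-(\sigma_p-\sigma)>\sigma$.

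*Stage $\sigma_p\le\sigma\le pQ$.* Now $\ell_y=L_p$. The wire $by$ carries no more flow, since by (R3) flow through $ab$ would raise $\ell_b$ above $L_p$. By (G1) and (R1), from now on $\ell_b$ equals $L_p$ plus the flow sent from $b$ into the concentrator.

The output wire has timestamp $pQ$, so it is unused in this stage. The edge $vt$ carries $(\sigma-\sigma_p)/\rho$ by (R1) and (R2). Hence $\ell_v=\sigma-Q-\eta\sigma_p$, and by (7) this is at least $L_p$ when $\sigma=pQ$.

*Stage $\sigma\ge pQ$.* The wire $va$ is now inactive by (G1). The inputs behave exactly as in Lemma 5.3. By (R2), the concentrator carries $N(\sigma-pQ)$. So it pulls one unit from each $w^g_K$ of the period, in order, and finishes by $\sigma=(p+1)Q$.

By (G3), the ladder is therefore used as in Lemma 5.4, with $g^*\delta\ge\rho(\sigma-Q)>\rho\sigma-Q$. That lemma gives all three conditions:

- (G1) holds since $(g+N)\delta<L_p$.
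- (G2) holds since $g\ge g^*$ when $\sigma\le\sigma_p$.
- (G3) holds since every exit has timestamp above $\rho\sigma+\eta T+Q>\sigma$.

By continuity there is no first time at which a condition fails.

While $\sigma\le T$, (R3) shows that each pair of edges $yt,vt$ carries at most $3T$. Each concentrator carries at most $NT$. There are fewer than $P$ periods, so the total is less than $M:=4PNT$. Hence $\ell_t(M)\ge T$.

**The planner.** Fix $j\le K$ and a residue modulo $2^{j-1}$. The $j$th edges of the chains in this residue class, joined by their links and an exit, form an $s$–$t$ path. It has capacity $1/(2^j\delta)$ and length at most
$$(p_0+3)Q+\eta T\le2T/R.$$
These paths are edge-disjoint. Their total capacity is $F=K/(2\delta)\ge KN/(2Q)$. If $40\lambda R^4Q\le K$, then
$$\frac{2T}R+\frac{\lambda M}F\le\frac{2T}R+\frac{8\lambda PQ}K\,T\le\frac{3T}R.\tag{8}$$

**Returning to the standard model.** Replace each $\tau_e$ by $\tau_e+\ell_v(0)-\ell_w(0)\ge0$. This shifts each label by a constant. Since $\ell_s(0)=\ell_t(0)=0$, it changes neither $\ell_t$ nor the length of any $s$–$t$ path.

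Next replace the inflow rate and every infinite capacity by a number $k\ge F$. Theorem 2.2 and (8) give $\mathrm{OPT}(\lambda M)\le3T/R$.

For large $k$, every equilibrium has makespan at least $3T/4$. Otherwise, take counterexamples with $k\to\infty$. Their functions $x_e$ are $1$-Lipschitz, so a subsequence converges uniformly. By (1) and induction in topological order, the labels and timestamps also converge uniformly. An edge that is inactive on a closed interval in the limit is inactive there for large $k$, and so carries no flow there. The limit is thus an ideal equilibrium with $\ell_t(M)\le3T/4$, a contradiction.

We conclude that $\mathrm{EQ}(M)\ge(R/4)\,\mathrm{OPT}(\lambda M)$. Finally, take $K=\lfloor\frac12\log_2m\rfloor$. For small enough $c_0$, the hypothesis of the theorem gives $40\lambda R^4Q\le K$. The number of edges is $O(K^22^K)$, which is at most $m$ for large $m$. ∎
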